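\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newcommand{\DD}{\mathbb{D}}\newcommand{\EE}{\mathbb{E}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}\newcommand{\PP}{\mathbb{P}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}\newcommand{\XX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}\newcommand{\Ind}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
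\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Nonlinear predictable representation and global solutions\\ of non-Markovian quadratic systems of backward SDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Backward SDEs give a nonlinear predictable representation of random variables on the Wiener space. For systems whose generator is quadratic in the gradient variable, a broad existence theory is available only in the Markovian case. The non-Markovian results require small data or a special form of the coupling.
We prove global existence for arbitrary measurable final data with values in an invariant compact convex set, provided that each point of this set is the minimum of a Lyapunov function.
This covers all bounded final data under the Bensoussan--Frehse and a priori boundedness conditions used by Xing \& \v Zitkovi\'c \cite{XZ18} in the Markovian case. It also covers generators with $|f|\le a|z|^2$ when $2a\|\xi\|_\infty<1$, whatever their local Lipschitz constant.
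As an application, the incomplete market of Kardaras, Xing \& \v Zitkovi\'c \cite{KXZ22} has an equilibrium for all bounded endowments.
Uniqueness fails under our assumptions. The solution is constructed inside a minimal random tube, in which every approximate solution is close to arbitrarily better ones.

\begin{center}\textbf{R\'esum\'e}\end{center}
Nous d\'emontrons l'existence globale pour des syst\`emes d'EDS r\'etrogrades quadratiques non markoviens, de donn\'ee terminale born\'ee et seulement mesurable, sous une condition d'invariance et une condition de Lyapunov. Le r\'esultat couvre la structure de Bensoussan et Frehse avec borne a priori, et fournit un \'equilibre en march\'e incomplet pour toutes les dotations born\'ees.
\end{abstract}

\section{Introduction}

A backward stochastic differential equation asks for a representation of a given random variable $\xi$ in the form
\begin{equation}\label{BSDE}
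Y_t=\xi+\int_t^Tf_s(Y_s,Z_s)\,ds-\int_t^TZ_s\,dW_s,\qquad t\in[0,T],
\end{equation}
with adapted processes $(Y,Z)$. For $f=0$, this is the predictable representation property of the Brownian motion $W$. Pardoux \& Peng \cite{PP90} solved the problem for Lipschitz generators and square integrable data. Briand, Delyon, Hu, Pardoux \& Stoica \cite{BDHPS03} and Ren, Touzi \& Yang \cite{RTY22} brought the Lipschitz theory down to $\mathbb L^1$-type data. In \cite{RTY22}, the difference of two solutions is controlled through a family of equivalent measures, and the truncated equations then produce a Cauchy sequence. In the scalar case, Kobylanski \cite{Kob00} treated generators with quadratic growth in $z$ by monotone approximation.

This paper is concerned with the case where neither argument is available: $Y$ is vector valued and $f$ is quadratic in $z$. The question appears in Peng's list of open problems \cite{Peng99}. Such systems describe nonzero-sum stochastic differential games \cite{BF02,EH03}, equilibria of incomplete markets \cite{KXZ22}, and martingales on manifolds \cite{Ken90,Dar95}. Frei \& dos Reis \cite{FdR11} showed that bounded data do not suffice for existence, so that some structure is needed.

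In the Markovian case, suitable structure conditions come from the regularity theory of Hildebrandt \& Widman \cite{HW77}, Struwe \cite{Str81} and Bensoussan \& Frehse \cite{BF02}. Xing \& \v Zitkovi\'c \cite{XZ18} formulated them as an a priori bound together with a Lyapunov function, and deduced global existence from H\"older estimates for the associated parabolic system. The same conditions give bounds on $Y$ and $Z$ for general $\xi$, but no compactness.

The non-Markovian results rely on stability estimates instead, and this restricts their scope. Tevzadze \cite{Tev08} needs $\xi$ to be small compared with the local Lipschitz constant of $f$, and Harter \& Richou \cite{HR19} need a small a priori BMO bound. Cheridito \& Nam \cite{CN15}, Hu \& Tang \cite{HT16}, Fan, Hu \& Tang \cite{FHT23}, Jackson \& \v Zitkovi\'c \cite{JZ22} and Jackson \cite{Jac23} treat diagonal, triangular and other special couplings. To our knowledge, existence for general bounded $\xi$ has remained open under the explicit structure conditions of \cite{XZ18}, and even for the equilibrium system of \cite{KXZ22}.

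Our main result, Theorem \ref{thm:main}, gives existence under these conditions, with no regularity of $\xi$. It asserts existence only, and Remark \ref{rem:nonunique} shows that uniqueness is false in this generality.

The proof starts from approximate solutions, which are obtained by chaining Markovian equations. They need not converge. However, an approximate solution is stable as long as its own energy $\int|Z|^2dt$ stays below a given level. We would therefore like to stop it at this level, and to continue it by a much better approximation. This is possible only if the stopped value is close to a point from which $\xi$ can be reached with arbitrarily small error, and the continuation must have the same property again. We construct a family of random compact sets which guarantees this, and obtain a Cauchy sequence by iteration.

Several ingredients have well-known ancestors. Two-point convex functions were used by Kendall \cite{Ken90}, and the final iteration is that of the abstract Mittag-Leffler theorem \cite[II.3.5]{Bou}. Self-generating sets of continuation values are classical in game theory, see Abreu, Pearce \& Stacchetti \cite{APS90} and Feinstein, Rudloff \& Zhang \cite{FRZ22}. The main new step is Proposition \ref{prop:closure}, which keeps approximate solutions close to such sets uniformly in time, even when their energy concentrates on vanishing time intervals.

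\vspace{2mm}
Section \ref{sec:prelim} fixes the notation, and Section \ref{sec:main} states the results. The a priori estimates are in Section \ref{sec:estimates}, and approximate solutions are constructed in Section \ref{sec:approx}. We prove the main theorem in Section \ref{sec:existence} and its corollaries in Section \ref{sec:applications}. A Dini-type lemma for submartingales is proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Canonical space}

Fix $T>0$ and integers $n,d\ge1$. Let $W$ be the canonical process on the $d$-dimensional Wiener space $(\Omega,\cF,\PP)$, and let $\FF=(\cF_t)_{t\le T}$ be its augmented filtration. All $\FF$-martingales are continuous, and all stopping times are predictable. We write $\EE_\tau:=\EE[\,\cdot\,|\cF_\tau]$.

Let $\cT$ be the set of $[0,T]$-valued stopping times, and $\DD:=\{j2^{-m}T:m\ge0,\ 0\le j\le2^m\}$. We denote by $\cT^s$ the set of stopping times with finitely many values, all in $\DD$. Given $\rho\in\cT$, we may round up an announcing sequence to sufficiently fine dyadic grids. This provides $\alpha_q\in\cT^s$ such that
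\begin{equation}\label{announce}
\alpha_q\to\rho\ \mbox{ in probability},\qquad \PP[\alpha_q>\rho]+\PP[\alpha_q=\rho>0]\to0 .
\end{equation}
By continuity of martingales, $\EE_{\alpha_q}[\zeta]\to\zeta$ in probability for all bounded $\cF_\rho$-measurable $\zeta$.

\subsection{Spaces and norms}

Matrices carry the Euclidean norm, and $z^i\in\RR^d$ is the $i$-th row of $z\in\RR^{n\times d}$.
\begin{itemize}
\item $\SSS^\infty$ is the space of bounded continuous adapted $\RR^n$-valued processes.
\item $\HH^2$ is the space of progressive $\RR^{n\times d}$-valued processes with $\EE\int_0^T|Z_t|^2dt<\infty$.
\item $\HH^{\rm BMO}$ is the space of $Z\in\HH^2$ with $\sup_{\tau\in\cT}\big\|\EE_\tau\int_\tau^T|Z_t|^2dt\big\|_\infty<\infty$.
\end{itemize}
We use the same names for processes of other dimensions. For $F:\RR^n\times\RR^{n\times d}\to\RR^n$, we set $\|F\|_*:=\sup_{y,z}|F(y,z)|/(1+|z|^2)$.

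\subsection{Random compact sets}

Let $\cG$ be a $\sigma$-algebra. A random nonempty compact set $A\subset\RR^n$ is $\cG$-measurable if $\dist(y,A)$ is $\cG$-measurable for all $y$. A \emph{selection} of $A$ is a $\cG$-measurable random variable with values in $A$. We use two standard facts without further mention. A $\cG$-measurable continuous random function attains its minimum over $A$ at a selection. The cluster points of a bounded sequence of $\cG$-measurable random variables form a $\cG$-measurable random compact set.

\section{Main results}\label{sec:main}

Let $X$ be a continuous adapted process with values in a separable metric space $\XX$. We consider generators
$$f_t(\omega,y,z):=F\big(X_t(\omega),y,z\big),\qquad F:\XX\times\RR^n\times\RR^{n\times d}\to\RR^n .$$
For instance, $X_t$ may be the pair $(t,W_{\cdot\wedge t})$, or any continuous adapted vector of coefficients.

\begin{assumption}\label{ass:F}
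The map $x\mapsto F(x,\cdot,\cdot)$ is continuous for $\|\cdot\|_*$. There is a constant $L$ such that $\|F(x,\cdot,\cdot)\|_*\le L$ and
$$|F(x,y,z)-F(x,y',z')|\le L(1+|z|^2)|y-y'|+L(1+|z|+|z'|)|z-z'|$$
for all values of the arguments.
\end{assumption}

We say that Assumption \ref{ass:F} holds \emph{locally} if it holds for $\chi(y)F$, for every $\chi\in C_c^\infty(\RR^n)$.

\subsection{Global existence}

For a $C^2$ function $\psi$ of $y$, we denote
$$\cL\psi(x,y,z):=\tfrac12\Tr\big[z^\intercal\nabla^2\psi(y)z\big]-\nabla\psi(y)\cdot F(x,y,z).$$

\begin{assumption}\label{ass:K}
There are a compact convex set $K\subset\RR^n$ with nonempty interior, and constants $c>0$ and $k,\gamma\ge0$, such that the following holds for all $(x,z)$.
\begin{enumerate}[$(i)$]
\item \textnormal{Invariance:} $K=\bigcap_l\{\psi_l\le0\}$ for finitely many $\psi_l\in C^2(\RR^n)$, and
$$\cL\psi_l(x,y,z)\ge-\gamma(1+|z|)\,|z^\intercal\nabla\psi_l(y)|\quad\mbox{whenever }\psi_l(y)>0 .$$
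\item \textnormal{Lyapunov functions:} there is a function $\varphi$, of class $C^4$ near $K\times K$, such that for all $y,p\in K$,
$$\varphi(p,p)=0,\qquad\varphi(y,p)\ge c|y-p|^2,\qquad\cL[\varphi(\cdot,p)](x,y,z)\ge c|z|^2-k .$$
\end{enumerate}
\end{assumption}

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:F} and \ref{ass:K} hold. Then, for every $\cF_T$-measurable $\xi$ with values in $K$, the system \eqref{BSDE} has a solution $(Y,Z)\in\SSS^\infty\times\HH^{\rm BMO}$, with $Y$ valued in $K$.
\end{theorem}

\begin{remark}[Comparison with Xing \& \v Zitkovi\'c \cite{XZ18}]
The abstract Markovian theorem of \cite{XZ18} uses a single Lyapunov function, whereas we require one centered at each point of $K$. Their explicit structure conditions provide such a family, see Corollary \ref{cor:BF}. We do not treat the case of a single Lyapunov function, nor generators which are merely measurable in time. The continuity of $X$ is used only in Proposition \ref{prop:approx}.
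\end{remark}

\begin{remark}[Comparison with convex geometry]
The inequality in Assumption \ref{ass:K} $(ii)$ involves the variable $y$ alone. Joint convexity in $(y,p)$, as in \cite{Ken90}, would compare any two solutions and imply uniqueness. Here, two solutions can be compared only when one of them has bounded energy, see Proposition \ref{prop:stability}.
\end{remark}

\subsection{Two classes of generators}

The first class is defined by the conditions of Bensoussan \& Frehse \cite{BF02} and Xing \& \v Zitkovi\'c \cite{XZ18}.

\begin{corollary}\label{cor:BF}
Let Assumption \ref{ass:F} hold locally, together with the following conditions.
\begin{enumerate}
\item[{\rm(BF)}] For each $r>0$, there are a constant $B$ and a locally bounded function $\kappa$, with $\kappa(u)=o(u^2)$ at infinity, such that for $|y|\le r$ and $i\le n$,
$$|F^i(x,y,z)|\le B\Big(|z^i||z|+\sum_{j<i}|z^j|^2\Big)+\kappa(|z|).$$
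\item[{\rm(AB)}] There are $\gamma\ge0$ and finitely many vectors $a_l$, positively spanning $\RR^n$, such that
$$a_l\cdot F(x,y,z)\le\gamma(1+|y|)+\gamma(1+|z|)\,|z^\intercal a_l| .$$
\end{enumerate}
Then \eqref{BSDE} has a solution in $\SSS^\infty\times\HH^{\rm BMO}$ for every bounded $\cF_T$-measurable $\xi$.
\end{corollary}

Both conditions hold if $|F^i|\le C(1+|z^i||z|)$ for all $i$. An example is $F^i=\frac12|z^i|^2-z^i\cdot\sum_jz^j$, the Nash system of $n$ players who control a common drift at quadratic cost.

The second class has no algebraic structure. Its threshold is that of the regularity theory for diagonal elliptic systems \cite{HW77}.

\begin{corollary}\label{cor:small}
Let Assumption \ref{ass:F} hold locally, and let $|F(x,y,z)|\le a|z|^2$. If $2a\|\xi\|_\infty<1$, then \eqref{BSDE} has a solution in $\SSS^\infty\times\HH^{\rm BMO}$.
\end{corollary}

\begin{remark}\label{rem:nonunique}
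Uniqueness fails in Corollary \ref{cor:small}, however small $a$ is. Take $n=2$, $d=1$ and
$$F(y,z):=\Big(0,\ \tfrac{\pi^2}8|z^1|^2\big((-\e)\vee y_2\wedge\e\big)\Big),\qquad\xi:=({\rm sgn}\,W_T,\,0).$$
Let $Y^1_t:=\EE_t[{\rm sgn}\,W_T]$. By It\^o's formula, $\big(Y^1,\lambda\cos(\pi Y^1/2)\big)$ is a solution for every $|\lambda|\le\e$.
\end{remark}

\subsection{Equilibrium of an incomplete market}

We consider the model of \cite{KXZ22}. Let $d\ge2$. A single asset in zero net supply has the dynamics $dS_t=\lambda_tdt+dW^1_t$. Agent $i\le n$ has a risk tolerance $\delta_i>0$ and an $\cF_T$-measurable endowment $E^i$, and maximizes
$$\EE\Big[-\exp\Big(-\frac1{\delta_i}\Big(\int_0^T\pi_t\,dS_t+E^i\Big)\Big)\Big]\quad\mbox{over }\pi\in\HH^{\rm BMO}.$$
A process $\lambda\in\HH^{\rm BMO}$ is an \emph{equilibrium} if there are optimal strategies $\pi^i$ with $\sum_i\pi^i=0$.

\begin{corollary}\label{cor:Radner}
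An equilibrium exists for all bounded endowments $E^1,\dots,E^n$.
\end{corollary}

This was known for endowments close to a Pareto optimum \cite{KXZ22}, and for Markovian endowments \cite{XZ18}.

\section{A priori estimates}\label{sec:estimates}

Assumptions \ref{ass:F} and \ref{ass:K} are in force throughout Sections \ref{sec:estimates}--\ref{sec:existence}. We denote by $\Lambda$ a Lipschitz constant of $\varphi$ on $K\times K$, and $\bar\varphi:=\max_{K\times K}\varphi$.

\begin{definition}
Let $\sigma\le\tau$ be in $\cT$. An \emph{approximate solution} on $[\sigma,\tau]$ is a c\`adl\`ag adapted $K$-valued process $Y$ on this interval, such that
$$dY_t=-f_t(Y_t,Z_t)\,dt+Z_t\,dW_t+dR_t$$
for some $Z\in\HH^2$ and some adapted c\`adl\`ag process $R$ of integrable variation. Its \emph{error} $|R|_{\sigma,\tau}$ is the variation of $R$ on $(\sigma,\tau]$. We denote by $\cA(\sigma,\tau)$ the set of approximate solutions on $[\sigma,\tau]$.
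\end{definition}

The pair $(Z,R)$ is determined by $Y$, and inherits the superscripts of $Y$. We shall use three elementary operations.
\begin{itemize}
\item Finitely many elements of $\cA(\sigma,\tau)$ can be pasted along an $\cF_\sigma$-measurable partition.
\item Given $Y\in\cA(\sigma,\tau)$ and $Y'\in\cA(\tau,\theta)$, the process equal to $Y$ before $\tau$ and to $Y'$ from $\tau$ on belongs to $\cA(\sigma,\theta)$. Its error is at most the sum of the two errors plus $|Y_\tau-Y'_\tau|$.
\item A constant $\cF_\sigma$-measurable value in $K$ defines an element of $\cA(\sigma,\tau)$, with error at most $L(\tau-\sigma)$.
\end{itemize}
It\^o's formula and Assumption \ref{ass:K} $(ii)$ give, for $Y\in\cA(\sigma,\tau)$ and $p\in K$,
\begin{equation}\label{lyap}
\varphi(Y_\sigma,p)+c\,\EE_\sigma\int_\sigma^\tau|Z_t|^2dt\le\EE_\sigma\Big[\varphi(Y_\tau,p)+k(\tau-\sigma)+\Lambda|R|_{\sigma,\tau}\Big].
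\end{equation}
In the next estimate, only one of the two processes is required to have bounded energy.

\begin{proposition}\label{prop:stability}
For each $N>0$, there is a constant $C_N$ with the following property. If $Y,Y'\in\cA(0,\sigma)$ and $\int_0^\sigma|Z_t|^2dt\le N$, then
$$\EE\int_0^\sigma\big(|Y'_t-Y_t|^2+|Z'_t-Z_t|^2\big)dt\le C_N\,\EE\Big[\varphi(Y'_\sigma,Y_\sigma)+|R|_{0,\sigma}+|R'|_{0,\sigma}\Big].$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} Set $\Phi(\delta,p):=\varphi(p+\delta,p)$. For $p$ in the interior of $K$, the function $\Phi(\cdot,p)$ has a minimum at $0$. Hence
$$\Phi(0,p)=0,\qquad\partial_\delta\Phi(0,p)=0,\qquad\partial^2_\delta\Phi(0,p)\ge2cI .$$
The two identities can be differentiated in $p$, and all these relations extend to $K$ by continuity. By Taylor's formula, for $p$ and $p+\delta$ in $K$,
\begin{equation}\label{taylor}
|\partial_\delta\Phi|+|\partial_\delta\partial_p\Phi|\le C|\delta|,\qquad|\Phi|+|\partial_p\Phi|+|\partial_p^2\Phi|\le C|\delta|^2,\qquad\partial_\delta^2\Phi\ge(2c-C|\delta|)I .
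\end{equation}

\noindent\textbf{Step 2.} Let $\delta:=Y'-Y$, $\zeta:=Z'-Z$, $\mu:=1+|Z|$ and $\Theta:=\Phi(\delta,Y)$. Denote by $b$ the drift of $\Theta$, without the contribution of $R$ and $R'$. By \eqref{taylor} and Assumption \ref{ass:F},
$$b\ge b_0-C|\delta|\mu|\zeta|-C|\delta|^2\mu^2,\qquad b_0:=\tfrac12\Tr[\zeta^\intercal\partial_\delta^2\Phi\,\zeta]-\partial_\delta\Phi\cdot\big(f(Y',Z+\zeta)-f(Y',Z)\big).$$
Fix $A\ge1$ with $cA^2\ge2k$. We distinguish two cases.
\begin{itemize}
\item If $|\zeta|\ge A\mu$, then $|f(Y',Z+\zeta)-f(Y',\zeta)|+|f(Y',Z)|\le C\mu|\zeta|$. The Lyapunov inequality at $(y,p,z)=(Y',Y,\zeta)$ gives $b_0\ge c|\zeta|^2-k-C|\delta|\mu|\zeta|$, and here $k\le\frac c2|\zeta|^2$.
\item If $|\zeta|<A\mu$, then $|f(Y',Z+\zeta)-f(Y',Z)|+|\zeta|^2\le C\mu|\zeta|$. The last inequality in \eqref{taylor} gives $b_0\ge c|\zeta|^2-C|\delta|\mu|\zeta|$.
\end{itemize}
In both cases, Young's inequality and $c|\delta|^2\le\Theta$ yield $b\ge\frac c4|\zeta|^2-C_1\mu^2\Theta$ for some constant $C_1$.

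\vspace{1mm}
\noindent\textbf{Step 3.} On $[0,\sigma]$, the process $\Gamma:=\exp(C_1\int_0^\cdot\mu^2dt)$ lies between $1$ and $\bar\Gamma:=e^{2C_1(T+N)}$. We apply It\^o's formula to $\Gamma\Theta$. For all stopping times $\theta\le\sigma$, this gives
$$\EE\Big[\Theta_\theta+\frac c4\int_\theta^\sigma|\zeta_t|^2dt\Big]\le\bar\Gamma\,\EE\Big[\Theta_\sigma+\Lambda|R|_{0,\sigma}+\Lambda|R'|_{0,\sigma}\Big].$$
We conclude by taking $\theta=0$, and then $\theta=t\wedge\sigma$ and integrating in $t$.
\end{proof}

\section{Construction of approximate solutions}\label{sec:approx}

\subsection{The Markovian equation}

The following lemma is a special case of the Markovian theory \cite{BF02,XZ18}. We include a short proof under our assumptions.

\begin{lemma}\label{lem:markov}
Let $x_0\in\XX$ and $0<b\le T$, and let $g:\RR^d\to K$ be smooth with bounded derivatives. Then the backward SDE on $[0,b]$ with generator $F(x_0,\cdot,\cdot)$ and final value $g(W_b)$ has a solution with $Y$ valued in $K$ and $Z$ bounded.
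\end{lemma}

\begin{proof}
Let $F_\ell(y,z):=F(x_0,y,\pi_\ell z)$, where $\pi_\ell$ is the projection on the ball of radius $\ell$. This generator is bounded and Lipschitz. Let $(P_s)$ be the semigroup of $W$. By the classical theory, the equation
$$u(t,\cdot)=P_{b-t}g+\int_t^bP_{r-t}F_\ell(u,\nabla u)(r,\cdot)\,dr$$
has a solution with $u$ and $\nabla u$ bounded and continuous. For all $(t,x)$, the pair $(Y_s,Z_s):=(u,\nabla u)(t+s,x+W_s)$ solves the backward SDE with generator $F_\ell$. For $t<t+s\le b$, differentiating the Gaussian kernel gives
\begin{align}
|\nabla u(t,x)|&\le|\nabla P_su(t+s,\cdot)(x)|+C_d\sqrt s\sup_{[t,t+s]\times\RR^d}|F_\ell(u,\nabla u)|,\label{duhamel}\\
|\nabla P_su(t+s,\cdot)(x)|&\le\|\nabla u(t+s,\cdot)\|_\infty\wedge\Big(C_d\,s^{-1/2}\,\EE\big[|Y_s-Y_0|^2\big]^{1/2}\Big).\label{bismut}
\end{align}
In Steps 1--3 we assume that $A:=\sup_{[t_0,b]\times\RR^d}|\nabla u|\le\ell$, and we take $t\ge t_0$. The truncation is then inactive.

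\vspace{1mm}
\noindent\textbf{Step 1.} We show that $u(t,x)\in K$. The processes $Y$ and $Z$ are bounded. By Assumption \ref{ass:K} $(i)$, on $\{\psi_l(Y)>0\}$ the drift of $\psi_l(Y)$ is at least $-C|Z^\intercal\nabla\psi_l(Y)|$. By It\^o's formula and Young's inequality, the drift of $(\psi_l(Y)^+)^3$ is at least $-C'(\psi_l(Y)^+)^3$. This process vanishes at the final time, hence everywhere by Gronwall's lemma.

\vspace{1mm}
\noindent\textbf{Step 2.} We claim that, for $s\le(b-t)\wedge\frac12$,
\begin{equation}\label{modulus}
\EE|Y_s-Y_0|^2\le\varpi(s):=C\Big(\frac1{\log(1/s)}+(1+\|\nabla g\|_\infty^2)\sqrt s\Big),
\end{equation}
where $C$ does not depend on $\ell$ or $t_0$. Let $s\le r\le b-t$, and $p:=\EE[Y_r]\in K$. We apply \eqref{lyap} on $[0,r]$ and on $[s,r]$. Together with the Gaussian Poincar\'e inequality, this gives
$$\EE|Y_s-Y_0|^2\le C\big(\Var(Y_r)+r\big)\le C\big(r\,\EE|Z_r|^2+r\big).$$
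If $b-t\le\sqrt s$, we take $r=b-t$, for which $|Z_r|\le\|\nabla g\|_\infty$. Otherwise, \eqref{lyap} gives $\int_s^{\sqrt s}\EE|Z_r|^2dr\le C$. There is then $r\in[s,\sqrt s]$ with $r\,\EE|Z_r|^2\le2C/\log(1/s)$. This proves \eqref{modulus}.

\vspace{1mm}
\noindent\textbf{Step 3.} Assume that $A\ge1$. Fix $\kappa\in(0,\frac12)$ with $2C_dL\kappa\le\frac14$, and let $s:=\kappa^2/A^2$. We use \eqref{duhamel}--\eqref{modulus} with the step $s\wedge(b-t)$. The last term of \eqref{duhamel} is at most $A/4$, and we obtain
$$A\le\max\Big\{\|\nabla g\|_\infty,\ \frac{C_d}\kappa\,\varpi\big(\kappa^2/A^2\big)^{1/2}A\Big\}+\frac A4 .$$
As $\varpi(0+)=0$, it follows that $A\le A_*$, for a constant $A_*\ge1\vee\|\nabla g\|_\infty$ independent of $\ell$ and $t_0$.

\vspace{1mm}
\noindent\textbf{Step 4.} Take $\ell:=2A_*$. By \eqref{duhamel}--\eqref{bismut}, there is $s_0>0$ such that the bound $|\nabla u|\le A_*$ on $[t_0,b]$ implies $|\nabla u|\le\ell$ on $[(t_0-s_0)^+,b]$. Step 3 then gives $|\nabla u|\le A_*$ on the larger interval. Starting from $t_0=b$, we reach $0$ in finitely many steps.
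\end{proof}

\subsection{General final data}

\begin{proposition}\label{prop:approx}
Let $\sigma\in\cT^s$, and let $\zeta$ be $\cF_\sigma$-measurable with values in $K$. For every $\e>0$, there is $Y\in\cA(0,\sigma)$ with $Y_\sigma=\zeta$ and $\EE|R|_{0,\sigma}\le\e$.
\end{proposition}

\begin{proof}
By backward induction over the values of $\sigma$, we may assume that $\sigma$ is deterministic. Fix $\eta\in(0,\frac12)$. For a grid $0=t_0<\dots<t_m=\sigma$, let $\cG_j$ be generated by $W_{t_1},\dots,W_{t_j}$. We can choose the grid, and finitely valued $\cG_j$-measurable $x_j\in\XX$, so that $\zeta_m:=\EE[\zeta|\cG_m]$ and
$$\Delta:=\max_j\sup_{t_j<t\le t_{j+1}}\|F(X_t,\cdot,\cdot)-F(x_j,\cdot,\cdot)\|_*$$
satisfy $\|\zeta-\zeta_m\|_{2}+\|\Delta\|_2\le\eta$, where $\|\cdot\|_2$ is the norm of $\mathbb L^2(\PP)$. Indeed, we first freeze $X$ on a coarse grid, by continuity. We then approximate each frozen value in probability by a finitely valued function of finitely many earlier values of $W$. Finally, we refine the grid. Note that $\Delta\le2L$.

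Suppose that a $\cG_{j+1}$-measurable $K$-valued $\zeta_{j+1}$ is given.  By conditioning and mollifying, both of which preserve the convex set $K$, we approximate it within $\eta/m$ in $\mathbb L^2$ by
$$\sum_l\Ind_{A_l}\,g_l(W_{t_{j+1}}-W_{t_j}).$$
Here $(A_l)$ is a finite $\cG_j$-measurable partition, $x_j$ is constant on each $A_l$, and the $g_l$ are as in Lemma \ref{lem:markov}. On $A_l$, we solve the equation on $[t_j,t_{j+1}]$ with generator $F(x_j,\cdot,\cdot)$ by that lemma. The initial value $\zeta_j$ is $\cG_j$-measurable, so that we can iterate.

We concatenate these solutions, and set $Y_\sigma:=\zeta$. The total size $U$ of the jumps of $Y$ satisfies $\|U\|_2\le2\eta$. Let $Q:=\int_0^\sigma|Z_t|^2dt$, and fix $p\in K$. It\^o's formula for $\varphi(Y,p)$ gives
$$cQ\le\bar\varphi+kT+\Lambda U+M,$$
where $M$ is a centered stochastic integral with $\EE M^2\le\Lambda^2\EE Q$. Hence $\EE Q$, and then $\|Q\|_2$, are bounded by a constant independent of $\eta$. The error of $Y$ for the generator $f$ is at most $U+\Delta(T+Q)$, whose expectation is $O(\eta)$.
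\end{proof}

\section{Existence}\label{sec:existence}

We now fix an $\cF_T$-measurable $\xi$ with values in $K$.

\subsection{Tubes and gauges}

\begin{definition}
A \emph{tube} is a family $V=(V_t)_{t\in\DD}$ of nonempty $\cF_t$-measurable random compact subsets of $K$, with $V_T=\{\xi\}$. We set
$$D^V_t(y):=\min_{p\in V_t}\varphi(p,y),\qquad y\in K .$$
\end{definition}

The function $D^V_t$ is $\Lambda$-Lipschitz, it vanishes on $V_t$, and $D_t^V(y)\ge c\dist(y,V_t)^2$. Families indexed by $\DD$ are evaluated at $\sigma\in\cT^s$ in the obvious way.

Let $G=(G_t)_{t\in\DD}$ be an adapted family of nonnegative continuous functions on $K$. For $\sigma\le\tau$ in $\cT^s$ and $Y\in\cA(\sigma,\tau)$, we define the cost
$$J^G_{\sigma,\tau}(Y):=|R|_{\sigma,\tau}+\sup_{t\in\DD\cap[\sigma,\tau]}G_t(Y_t).$$
We write $J^V$ when $G=D^V$.

\begin{definition}\label{def:invariant}
A tube $V$ is \emph{invariant} if, for all $\sigma\in\cT^s$ and all selections $\zeta$ of $V_\sigma$,
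$$\inf\big\{\EE\,J^V_{0,\sigma}(Y):\ Y\in\cA(0,\sigma),\ Y_\sigma=\zeta\big\}=0 .$$
\end{definition}

By Proposition \ref{prop:approx}, the tube $V^0$ defined by $V_t^0:=K$ for $t<T$ is invariant. Invariance says that one can move backward in time inside the tube. Our aim is an invariant tube in which one can also move forward from every point.

\begin{definition}
A \emph{gauge} is an adapted family $(G_t)_{t\in\DD}$ of $\Lambda$-Lipschitz functions from $K$ to $[0,\bar\varphi]$, such that $(G_t(y)+kt)_{t\in\DD}$ is a submartingale for every $y\in K$.
\end{definition}

An increasing limit of gauges is a gauge. The next lemma is proved in the Appendix. In its statement, $\|\cdot\|_K$ is the uniform norm on $K$.

\begin{lemma}\label{lem:dini}
Let $G$ be a gauge.
\begin{enumerate}[$(i)$]
\item Almost surely, $G$ has limits $G_{t-}$ and $G_{t+}$ for $\|\cdot\|_K$ at all $t\in[0,T]$, with the conventions $G_{0-}:=G_0$ and $G_{T+}:=G_T$. Moreover,
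$$\lim_{h\downarrow0}\ \sup\big\{G_s(y)-G_t(y):\ y\in K,\ s,t\in\DD,\ s\le t\le s+h\big\}=0 .$$
\item Let $G^m$ be gauges increasing to $G$, let $\eta>0$, and let $\theta\le\sigma$ be in $\cT^s$. On the event where $\|G_{t+}-G_{t-}\|_K\le\eta$ for all $t\in[\theta,\sigma)$, we have a.s.
$$\limsup_{m\to\infty}\ \sup_{t\in\DD\cap[\theta,\sigma]}\|G_t-G^m_t\|_K\le\eta .$$
\end{enumerate}
\end{lemma}

\subsection{A closure property of invariant tubes}

The convergence in Lemma \ref{lem:dini} $(ii)$ need not be uniform near the jumps of $G$. Just after such a jump, approximate solutions may travel a fixed distance in vanishing time, far from the limiting tube. We now show that they can be chosen to be constant around these times.

\begin{proposition}\label{prop:closure}
Let $V$ be a tube, and let $G^m$ be gauges increasing to $D:=D^V$. Assume that, for all $m$, all $\sigma\in\cT^s$ and all selections $\zeta$ of $V_\sigma$,
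\begin{equation}\label{hypclosure}
\inf\big\{\EE\,J^{G^m}_{0,\sigma}(Y):\ Y\in\cA(0,\sigma),\ Y_\sigma=\zeta\big\}=0 .
\end{equation}
Then $V$ is invariant.
\end{proposition}

\begin{proof}
The family $D$ is a gauge. Fix $\eta>0$. Let $\rho_1,\rho_2,\dots$ be the successive times $t\in[0,T)$ at which $\|D_{t+}-D_{t-}\|_K>\eta$, with $\rho_i:=T$ when there are fewer than $i$ of them. These are stopping times, and $\rho_i=T$ for large $i$, a.s. We prove the following statement by induction on $i\ge0$.
\begin{quote}
$(S_i)$ For all $\sigma\in\cT^s$, all selections $\zeta$ of $V_\sigma$ and all $\e>0$, there is $Y\in\cA(0,\sigma)$ with $Y_\sigma=\zeta$, $\EE|R|_{0,\sigma}\le\e$, and
$$\PP\Big[\sup_{t\in\DD\cap[0,\sigma]}D_t(Y_t)>2\eta\Big]\le\PP[\rho_{i+1}<\sigma]+\e .$$
\end{quote}
Since $D\le\bar\varphi$, the proposition follows by choosing $\eta$ and $\e$ small, and then $i$ large.

\vspace{1mm}
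\noindent\textbf{Step 1.} Fix $\sigma$ and $\zeta$. By \eqref{hypclosure}, there are $Y^m\in\cA(0,\sigma)$ with $Y^m_\sigma=\zeta$ and $\EE J^{G^m}_{0,\sigma}(Y^m)\le2^{-m}$. For $\theta\in\cT^s$ with $\theta\le\sigma$, let $A_\theta$ be the set of cluster points of $(Y^m_\theta)_m$. For $m\ge l$, we have $G^l_\theta(Y^m_\theta)\le G^m_\theta(Y^m_\theta)$, and the right-hand side tends to $0$ a.s. Therefore $A_\theta\subset V_\theta$.

Let $y$ be $\cF_\theta$-measurable with values in $K$, and let $\e>0$. We claim that there is $Y\in\cA(\theta,\sigma)$ with $Y_\sigma=\zeta$ and
\begin{equation}\label{lastpiece}
\begin{gathered}
\EE\big[|Y_\theta-y|+|R|_{\theta,\sigma}\big]\le\EE\dist(y,A_\theta)+\e,\\
\PP\Big[\sup_{t\in\DD\cap[\theta,\sigma]}D_t(Y_t)>2\eta,\ \mbox{ no }\rho_j\mbox{ lies in }[\theta,\sigma)\Big]\le\e .
\end{gathered}
\end{equation}
Given $m_0<m_1$, let $\nu$ be the first minimizer of $|Y^m_\theta-y|$ over $m_0\le m\le m_1$. It is $\cF_\theta$-measurable, so that $Y:=Y^\nu$ belongs to $\cA(\theta,\sigma)$. Moreover,
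$$\EE J^{G^{m_0}}_{\theta,\sigma}(Y)\le\sum_{m\ge m_0}\EE J^{G^m}_{0,\sigma}(Y^m)\le2^{1-m_0}.$$
For large $m_0$, the second line of \eqref{lastpiece} follows from Lemma \ref{lem:dini} $(ii)$, uniformly in $m_1$. Since $\inf_{m\ge m_0}|Y^m_\theta-y|\le\dist(y,A_\theta)$, the first line then holds for large $m_1$.

Taking $\theta=0$ and $y\in A_0$, we obtain $(S_0)$.

\vspace{1mm}
\noindent\textbf{Step 2.} Let $i\ge1$ and $\rho:=\rho_i\wedge\sigma$. We construct an $\cF_\rho$-measurable $y\in K$, and times $\theta_q\in\cT^s$ with $\rho\le\theta_q\le\sigma$, such that
\begin{equation}\label{rightlimit}
\theta_q>\rho\ \mbox{ on }\{\rho<\sigma\},\qquad\theta_q\to\rho\quad\mbox{and}\quad\dist(y,A_{\theta_q})\to0\ \mbox{ in probability}.
\end{equation}
Let $\tau_j$ be the minimum of $\sigma$ and of the first multiple of $2^{-j}T$ strictly larger than $\rho$. Then $\tau_j\in\cT^s$ decreases to $\rho$. Choose selections $y_j$ of $A_{\tau_j}$. The set of cluster points of $(y_j)$ is measurable with respect to $\bigcap_j\cF_{\tau_j}=\cF_\rho$. Let $y$ be a selection of this set.

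Given $q\ge1$, choose $q'>q$ such that, with probability at least $1-1/q$, some $j\in[q,q']$ satisfies $|y_j-y|\le1/q$. Let $\theta_q:=\tau_j$ for the largest such $j$, and $\theta_q:=\tau_q$ if there is none. This is a stopping time, because the times $\tau_j$ are inspected in chronological order and $y_j-y$ is $\cF_{\tau_j}$-measurable. It satisfies \eqref{rightlimit}.

\vspace{1mm}
\noindent\textbf{Step 3.} Let $\alpha_q$ be given by \eqref{announce}, and set $\beta_q:=\alpha_q\wedge\theta_q$. Then $\beta_q\to\rho$ in probability and $\PP[\beta_q>\rho]\to0$. Since $A_{\theta_q}\subset V_{\theta_q}$, we have $D_{\theta_q}(y)\to0$ in probability. By Lemma \ref{lem:dini} $(i)$,
\begin{equation}\label{window}
\sup_{t\in\DD\cap[\beta_q,\theta_q]}D_t(y)\to0\quad\mbox{in probability}.
\end{equation}
Let $p_q$ be a selection of $V_{\beta_q}$ nearest to $\EE_{\beta_q}[y]$. We have $\EE_{\beta_q}[y]\to y$, and $\dist(y,V_{\beta_q})\to0$ by \eqref{window}. Hence $p_q\to y$ in probability.

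\vspace{1mm}
\noindent\textbf{Step 4.} Assume $(S_{i-1})$. We concatenate three approximate solutions.
\begin{itemize}
\item On $[0,\beta_q]$, we use $(S_{i-1})$ with final value $p_q$ and $\e=1/q$. Note that $\PP[\rho_i<\beta_q]\le\PP[\rho<\beta_q]\to0$.
\item On $[\beta_q,\theta_q]$, we use the constant $p_q$. Its error is at most $L(\theta_q-\beta_q)$, and the supremum of $D_t(p_q)$ on this interval tends to $0$ in probability, by \eqref{window}.
\item On $[\theta_q,\sigma]$, we use \eqref{lastpiece} with the point $y$ and $\e=1/q$. On $\{\rho_{i+1}\ge\sigma\}$, no $\rho_j$ lies in $[\theta_q,\sigma)$: either $\rho_i<\sigma$ and then $\theta_q>\rho_i$, or $\theta_q=\sigma$.
\end{itemize}
The mismatch at time $\theta_q$ tends to $0$ in $\mathbb L^1$, by \eqref{lastpiece}, \eqref{rightlimit} and $p_q\to y$. For large $q$, the concatenation therefore satisfies the requirements of $(S_i)$.
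\end{proof}

\subsection{A minimal invariant tube}

Let $V$ be an invariant tube. For $t\in\DD$ and $p\in K$, we measure the cost of reaching $\xi$ from $p$ by
$$w_t(p):=\essinf\Big\{|Y_t-p|+\EE_t\,J^V_{t,T}(Y):\ Y\in\cA(t,T),\ Y_T=\xi\Big\}.$$
We choose a version which is $1$-Lipschitz in $p$. The family in braces is directed downward, by pasting. Let $\sigma\in\cT^s$, and let $p$ be $\cF_\sigma$-measurable with values in $K$. By pasting again, and approximating $p$ by finitely valued variables, we see that the same formula holds for $w_\sigma(p)$, and that the essential infimum is a decreasing limit. By concatenation, it follows that
\begin{equation}\label{dpp}
w_s(Y_s)\le\EE_s\big[J^V_{s,\sigma}(Y)+w_\sigma(Y_\sigma)\big]\ \mbox{ on }\{s\le\sigma\},\qquad s\in\DD,\ Y\in\cA(0,\sigma).
\end{equation}

\begin{lemma}\label{lem:successor}
Let $V$ be an invariant tube. Then $D^V$ is a gauge, and $V'_t:=\{p\in V_t:w_t(p)=0\}$ defines an invariant tube.
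\end{lemma}

\begin{proof}
\textbf{Step 1.} By invariance, there are $Y^j\in\cA(0,T)$ with $Y^j_T=\xi$ and $\EE J^V_{0,T}(Y^j)\to0$. Then $w_t(Y^j_t)+\dist(Y^j_t,V_t)\to0$ in probability. By compactness, $V'_t$ is nonempty. Thus $V'$ is a tube. For $m\ge0$, define
$$G^m_t(y):=\min_{p\in V_t}\big\{\varphi(p,y)+m\,w_t(p)\big\}.$$
These functions are $\Lambda$-Lipschitz, $G^0=D^V$, and $G^m$ increases to $D^{V'}\le\bar\varphi$. Projecting a point $y'\in K$ on $V_t$, we get
\begin{equation}\label{project}
G^m_t(y)\le\varphi(y',y)+m\,w_t(y')+(\Lambda+m)\dist(y',V_t).
\end{equation}

\noindent\textbf{Step 2.} We show that $G^m$ is a gauge. Let $s<t$ be in $\DD$, let $y\in K$, and let $p$ be a selection of $V_t$ attaining $G^m_t(y)$. By invariance, there are $Y^j\in\cA(0,t)$ with $Y^j_t=p$ and $\EE J^V_{0,t}(Y^j)\to0$. We use \eqref{project} at time $s$ with $y'=Y^j_s$, followed by \eqref{lyap} and \eqref{dpp}:
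$$G^m_s(y)\le\EE_s\big[\varphi(p,y)+m\,w_t(p)\big]+k(t-s)+(\Lambda+m)\Big(\EE_sJ^V_{s,t}(Y^j)+\dist(Y^j_s,V_s)\Big).$$
The last term tends to $0$ in probability. Hence $G^m_s(y)\le\EE_s[G^m_t(y)]+k(t-s)$.

\vspace{1mm}
\noindent\textbf{Step 3.} We verify \eqref{hypclosure} for $V'$. Let $\zeta$ be a selection of $V'_\sigma\subset V_\sigma$. By invariance of $V$, there are $Y^j\in\cA(0,\sigma)$ with $Y^j_\sigma=\zeta$ and $\EE J^V_{0,\sigma}(Y^j)\to0$. Since $w_\sigma(\zeta)=0$, \eqref{project} and \eqref{dpp} give
$$G^m_t(Y^j_t)\le m\,\EE_t\big[J^V_{0,\sigma}(Y^j)\big]+(\Lambda+m)\big(J^V_{0,\sigma}(Y^j)/c\big)^{1/2}\qquad\mbox{on }\{t\le\sigma\}.$$
By Doob's maximal inequality, the supremum over $t$ tends to $0$ in probability. It also tends to $0$ in $\mathbb L^1$, as $G^m$ is bounded. We conclude by Proposition \ref{prop:closure}.
\end{proof}

\begin{proposition}\label{prop:minimal}
There is an invariant tube $V$ such that, for all $\sigma\in\cT^s$ and all selections $p$ of $V_\sigma$,
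\begin{equation}\label{forward}
\inf\Big\{\EE\big[|Y_\sigma-p|+J^V_{\sigma,T}(Y)\big]:\ Y\in\cA(\sigma,T),\ Y_T=\xi\Big\}=0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $(t_j,y_j)_{j\ge1}$ enumerate the product of $\DD$ with a countable dense subset of $K$. For a tube $U$, set
$$\mathfrak m(U):=\sum_j2^{-j}\,\EE\,D^U_{t_j}(y_j)\le\bar\varphi .$$
If $U'\subset U$, then $\mathfrak m(U')\ge\mathfrak m(U)$, with equality only if $U'=U$ a.s. Starting from $V^0$, choose invariant tubes $V^{m+1}\subset V^m$ such that
$$\mathfrak m(V^{m+1})\ge\sup\big\{\mathfrak m(U):\ U\subset V^m\mbox{ invariant}\big\}-2^{-m}.$$
By compactness, $V_t:=\bigcap_mV^m_t$ defines a tube, and $D^{V^m}$ increases to $D^V$. The $D^{V^m}$ are gauges by Lemma \ref{lem:successor}. A selection of $V_\sigma$ is a selection of each $V^m_\sigma$, so that \eqref{hypclosure} holds with $G^m=D^{V^m}$. By Proposition \ref{prop:closure}, $V$ is invariant.

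The tube $V'\subset V$ of Lemma \ref{lem:successor} is invariant and contained in every $V^m$. Hence
$$\mathfrak m(V')\le\mathfrak m(V^{m+1})+2^{-m}\le\mathfrak m(V)+2^{-m}\qquad\mbox{for all }m .$$
Thus $V'=V$. In other words, $w_t$ vanishes on $V_t$, which is \eqref{forward}.
\end{proof}

\subsection{Proof of the main result}

Let $V$ be given by Proposition \ref{prop:minimal}. For $\delta\in(0,1]$, let
$$\cA_\delta:=\big\{Y\in\cA(0,T):\ Y_T=\xi,\ \EE J^V_{0,T}(Y)\le\delta\big\}.$$
These sets are nonempty by invariance. By \eqref{lyap}, there is $C_0$ such that $\EE\int_0^T|Z_t|^2dt\le C_0$ on $\cA_1$. We use the distance
$$\mathbf d(Y,Y'):=\EE\Big[1\wedge\Big(\int_0^T\big(|Y_t-Y'_t|^2+|Z_t-Z'_t|^2\big)dt\Big)^{1/2}\Big].$$

\begin{proposition}\label{prop:shadow}
For each $\e>0$, there is $\delta\in(0,1]$ with the following property. For all $Y\in\cA_\delta$ and all $\delta'\in(0,1]$, there is $Y'\in\cA_{\delta'}$ with $\mathbf d(Y,Y')\le\e$.
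\end{proposition}

\begin{proof}
Let $N:=2C_0/\e$ and $Y\in\cA_\delta$, with $\delta$ to be chosen. Define
$$\tau:=\inf\Big\{t:\int_0^t|Z_s|^2ds\ge N\Big\}\wedge T,$$
so that $\PP[\tau<T]\le\e/2$. By right continuity, there is $\sigma\in\cT^s$ with $\sigma\ge\tau$ and $\EE[|Y_\sigma-Y_\tau|+\sigma-\tau]\le\delta$. The process $U:=Y_{\cdot\wedge\tau}$ belongs to $\cA(0,\sigma)$. Its energy is at most $N$, and its expected error is at most $(1+L)\delta$. Let $p$ be a selection of $V_\sigma$ attaining $D^V_\sigma(Y_\sigma)$. Then
$$\EE\,\varphi(p,U_\sigma)\le\EE\big[D^V_\sigma(Y_\sigma)+\Lambda|Y_\sigma-Y_\tau|\big]\le(1+\Lambda)\delta .$$
By invariance and by \eqref{forward}, there are $Y^1\in\cA(0,\sigma)$ and $Y^2\in\cA(\sigma,T)$ with $Y^1_\sigma=p$, $Y^2_T=\xi$, and
$$\EE\big[J^V_{0,\sigma}(Y^1)+|Y^2_\sigma-p|+J^V_{\sigma,T}(Y^2)\big]\le\delta\wedge\delta' .$$
Their concatenation $Y'$ belongs to $\cA_{\delta'}$. On $\{\tau=T\}$, we have $U=Y$ and $Y'=Y^1$ on $[0,T)$. Proposition \ref{prop:stability}, applied to $U$ and $Y^1$, therefore gives
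$$\mathbf d(Y,Y')\le\frac\e2+\big(C_N(3+L+\Lambda)\delta\big)^{1/2}.$$
As $N$ depends only on $\e$, we can choose $\delta$ such that the right-hand side is at most $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta_m\le2^{-m}$ correspond to $\e=2^{-m}$ in Proposition \ref{prop:shadow}. Choose $Y^1\in\cA_{\delta_1}$, and then $Y^{m+1}\in\cA_{\delta_{m+1}}$ with $\mathbf d(Y^m,Y^{m+1})\le2^{-m}$. Almost surely, $(Y^m,Z^m)$ converges in $\mathbb L^2(dt)$ to a progressive pair $(\bar Y,Z)$, and $|R^m|_{0,T}\to0$. By Fatou's lemma, $Z\in\HH^2$. By Assumption \ref{ass:F} and dominated convergence,
$$\int_0^T|f_t(Y^m_t,Z^m_t)-f_t(\bar Y_t,Z_t)|\,dt\to0\quad\mbox{a.s.}$$
Consequently, $Y^m$ converges uniformly on $[0,T]$, in probability, to
$$Y_t:=\xi+\int_t^Tf_s(\bar Y_s,Z_s)\,ds-\int_t^TZ_s\,dW_s .$$
This process is continuous, adapted and $K$-valued, and it equals $\bar Y$ almost everywhere. Hence $(Y,Z)$ solves \eqref{BSDE}. Finally, $Z\in\HH^{\rm BMO}$ by \eqref{lyap}.
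\end{proof}

\section{Verification of the structure conditions}\label{sec:applications}

\subsection{The Bensoussan--Frehse class}

\begin{proof}[Proof of Corollary \ref{cor:BF}]
\textbf{Step 1: invariance.} There is $C_1$ such that $|y|\le C_1\max_la_l\cdot y$ for all $y$. Let $\lambda:=2\gamma C_1+1$ and $K:=\{y:a_l\cdot y\le r\mbox{ for all }l\}$. We take $r\ge1+\gamma e^{\lambda T}$ so large that $e^{\lambda T}\xi\in K$. Let $\chi$ be smooth, with values in $[0,1]$, equal to $1$ on $K$ and supported in $2K$. Define
$$\hat F\big((t,x),y,z\big):=\chi(y)\Big[e^{\lambda t}F\big(x,e^{-\lambda t}y,e^{-\lambda t}z\big)-\lambda y\Big].$$
This generator satisfies Assumption \ref{ass:F} with the process $(t,X_t)$, and it satisfies (BF). If $(\hat Y,\hat Z)$ is a $K$-valued solution for the data $(\hat F,e^{\lambda T}\xi)$, then $e^{-\lambda t}(\hat Y_t,\hat Z_t)$ solves \eqref{BSDE}.

Let $\psi_l(y):=a_l\cdot y-r$. If $y\in2K$ and $\psi_l(y)>0$, then (AB) gives
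$$a_l\cdot\hat F\le\chi(y)\Big[\gamma e^{\lambda T}+2\gamma C_1r-\lambda r+\gamma(1+|z|)|z^\intercal a_l|\Big]\le\gamma(1+|z|)|z^\intercal a_l| .$$
Outside $2K$, we have $\hat F=0$. Hence Assumption \ref{ass:K} $(i)$ holds.

\vspace{1mm}
\noindent\textbf{Step 2: Lyapunov functions.} We use the iterated exponentials of \cite{BF02,XZ18}. Let $B$ and $\kappa$ be given by (BF) for $\hat F$ on $K$. For $v\in K-K$ and parameters $\alpha_i\ge1$, set
$$c_i:=\cosh(\alpha_iv_i),\qquad H_{n+1}:=0,\qquad H_i:=\exp(c_i+H_{i+1}),\qquad P_i:=H_1\cdots H_i,$$
and $h:=H_1$. Given $z$, define $\eta_{n+1}:=0$ and $\eta_i:=\alpha_i\sinh(\alpha_iv_i)z^i+H_{i+1}\eta_{i+1}$. Direct differentiation gives
$$\partial_ih=\alpha_i\sinh(\alpha_iv_i)P_i,\qquad\Tr[z^\intercal\nabla^2h\,z]=\sum_iP_i\big(|\eta_i|^2+\alpha_i^2c_i|z^i|^2\big).$$
Since $\partial_ih\,z^i=P_i\eta_i-P_{i+1}\eta_{i+1}$, we have
$$B\sum_i|\partial_ih||z^i||z|\le2B\sum_iP_i|\eta_i||z|\le\sum_iP_i\Big(\frac12|\eta_i|^2+2B^2|z|^2\Big).$$
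Moreover, $|\partial_ih|\le\alpha_ic_iP_i$ and $1\le P_i\le P_j$ for $i\le j$. Therefore
$$\tfrac12\Tr[z^\intercal\nabla^2h\,z]-\nabla h\cdot\hat F\ \ge\ \sum_jP_j\,\Big(\frac{\alpha_j^2}2-2nB^2-\sum_{i>j}\big(2B^2+B\alpha_ic_i\big)\frac{P_i}{P_j}\Big)|z^j|^2-C\kappa(|z|).$$
The inner sum is bounded on $K-K$ in terms of $\alpha_{j+1},\dots,\alpha_n$ only. We choose $\alpha_n,\alpha_{n-1},\dots,\alpha_1$ successively, so that each coefficient of $|z^j|^2$ is at least $2$. As $\kappa(u)=o(u^2)$, the right-hand side is then at least $|z|^2-k$ for some $k$. Finally, $\nabla h(0)=0$ and $\nabla^2h\ge I$. Thus $\varphi(y,p):=h(y-p)-h(0)$ satisfies Assumption \ref{ass:K} $(ii)$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The growth condition}

\begin{proof}[Proof of Corollary \ref{cor:small}]
Choose $\|\xi\|_\infty<M<r$ with $2ar<1$, and let $K:=\{|y|\le M\}$. We multiply $F$ by a smooth function of $y$ with values in $[0,1]$, equal to $1$ on $K$ and supported in $\{|y|<r\}$. For $\psi(y):=|y|^2-M^2$, we then have $\cL\psi\ge(1-2ar)|z|^2\ge0$. This is Assumption \ref{ass:K} $(i)$.

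For $y,p\in K$, define
$$q:=\frac{|y-p|^2}{r^2-|y|^2},\qquad\beta:=\frac{2(1+q)}{r^2-|y|^2}\ge\frac2{r^2}.$$
Differentiating in $y$, we find
$$\nabla q=\beta\Big(y-\frac p{1+q}\Big),\qquad\nabla^2q=\beta I+\frac{2\,(\nabla q\,y^\intercal+y\,\nabla q^\intercal)}{r^2-|y|^2}.$$
The definition of $q$ gives
$$\Big|y-\frac p{1+q}\Big|^2=\frac{qr^2-|p|^2}{1+q}+\frac{|p|^2}{(1+q)^2}\le r^2,$$
so that $|\nabla q|\le r\beta$. Fix $\e>0$ with $2ar<1-\e$. By Young's inequality, there is $A\ge1$ such that $\Tr[z^\intercal\nabla^2q\,z]\ge(1-\e)\beta|z|^2-A|z^\intercal\nabla q|^2$ on $K\times K$. For $\varphi:=e^{Aq}-1$, it follows that
$$\cL[\varphi(\cdot,p)]\ge Ae^{Aq}\beta\Big(\frac{1-\e}2-ar\Big)|z|^2,\qquad\varphi\ge\frac{|y-p|^2}{r^2}.$$
Hence Assumption \ref{ass:K} $(ii)$ holds, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The equilibrium system}

\begin{proof}[Proof of Corollary \ref{cor:Radner}]
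Let $\alpha_i:=\delta_i/\sum_j\delta_j$, and write $z^i=(\mu^i,\nu^i)\in\RR\times\RR^{d-1}$. Following \cite{KXZ22,XZ18}, we consider \eqref{BSDE} with $\xi^i:=E^i/\delta_i$ and
$$F^i(z):=-\tfrac12|\nu^i|^2+\tfrac12\lambda^2-\lambda\mu^i,\qquad\lambda:=\sum_j\alpha_j\mu^j .$$
We have $-F^i\le\frac12|z^i|^2$ and $\sum_i\alpha_iF^i\le0$. So (AB) holds with the vectors $-e_1,\dots,-e_n,\alpha$, and this condition is preserved by linear changes of coordinates. In the coordinates $(y_1-y_n,\dots,y_{n-1}-y_n,y_n)$, condition (BF) holds because
$$|F^i-F^n|\le C|z^i-z^n||z|,\qquad|F^n|\le C|z|^2 .$$
By Corollary \ref{cor:BF}, there is a solution in $\SSS^\infty\times\HH^{\rm BMO}$. It defines $\lambda\in\HH^{\rm BMO}$.

For $\pi=\delta_i\theta\in\HH^{\rm BMO}$, It\^o's formula gives
$$\exp\Big(-\int_0^T\theta_t\,dS_t-\xi^i\Big)=e^{-Y_0^i}\,\mathcal E\Big(-\int_0^\cdot(\theta_t+\mu^i_t,\nu^i_t)\cdot dW_t\Big)_T\exp\Big(\frac12\int_0^T(\theta_t+\mu^i_t-\lambda_t)^2dt\Big).$$
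The stochastic exponential $\mathcal E$ of a BMO martingale has expectation $1$. Hence $\pi^i:=\delta_i(\lambda-\mu^i)$ is optimal for agent $i$. By the definition of $\lambda$, we have $\sum_i\pi^i=0$.
\end{proof}

\appendix
\section{Appendix}

\subsection{A Dini lemma for submartingales}

\begin{proof}[Proof of Lemma \ref{lem:dini}]
All the functions involved are $\Lambda$-Lipschitz on the compact set $K$. It is therefore enough to construct null sets for $y$ in a countable dense subset, and pointwise limits are uniform in $y$.

\vspace{1mm}
\noindent\textbf{Step 1.} Fix $y$, and omit it from the notation. The bounded submartingale $(G_t+kt)_{t\in\DD}$ has one-sided limits, and $(G_{t+}+kt)_{t\le T}$ is a c\`adl\`ag submartingale. By the Doob--Meyer decomposition,
$$G_{t+}+kt=M_t+A_t,$$
where $M$ is a martingale, hence continuous, and $A$ is nondecreasing. For $t\in\DD$, we have $G_t\le\EE_t[G_{t+}]=G_{t+}$. Letting $s\uparrow t$ in $G_s\le\EE_s[G_t]+k(t-s)$, we also get $G_{t-}\le G_t$. Consequently, a.s.,
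\begin{equation}\label{order}
G_{t-}\le G_{t+}\ \mbox{ for all }t\in[0,T],\qquad G_{t-}\le G_t\le G_{t+}\ \mbox{ for all }t\in\DD .
\end{equation}
For $s<t$ in $\DD$, it follows that $G_s-G_t\le G_{s+}-G_{t-}\le M_s-M_t+k(t-s)$. This proves $(i)$.

\vspace{1mm}
\noindent\textbf{Step 2.} Let $\hat G_t:=\sup_mG^m_{t-}$. We show that, a.s.,
\begin{equation}\label{leftlimit}
G_{t-}\le\hat G_t\quad\mbox{for all }t\in[0,T].
\end{equation}
This is clear for $t=0$. Both sides are predictable. By the section theorem \cite[IV.85]{DM78}, it suffices to prove \eqref{leftlimit} at an arbitrary $\rho\in\cT$ with $\rho>0$. Let $\alpha_q$ be as in \eqref{announce}. The decomposition of Step 1, applied to $G^m$, gives
$$G^m_{\alpha_q}\le\EE_{\alpha_q}\big[G^m_{\rho-}+k|\rho-\alpha_q|\big]\quad\mbox{on }\{\alpha_q<\rho\}.$$
Letting $m\to\infty$, we obtain $G_{\alpha_q}\le\EE_{\alpha_q}[\hat G_\rho+k|\rho-\alpha_q|]$ on the same event, whose probability tends to $1$. Letting $q\to\infty$, we get $G_{\rho-}\le\hat G_\rho$.

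\vspace{1mm}
\noindent\textbf{Step 3.} Fix $\omega$ in the event of $(ii)$, outside the above null sets, and suppose that the conclusion fails. Then there are $\eta'>\eta$, $m_l\to\infty$, $y_l\to y$ and $t_l\in\DD\cap[\theta,\sigma]$ with $t_l\to t$, such that
$$G_{t_l}(y_l)-G^{m_l}_{t_l}(y_l)\ge\eta' .$$
Since $G^m_\sigma\to G_\sigma$ uniformly on $K$, we have $t_l<\sigma$ for large $l$. If $t=\sigma$, then $G_{t_l}(y_l)\to G_{t-}(y)$. If $t<\sigma$, we use \eqref{order} and the bound on the jump at $t$. In both cases,
$$\limsup_lG_{t_l}(y_l)\le G_{t-}(y)+\eta .$$
On the other hand, for each $m$, monotonicity and \eqref{order} give
$$\liminf_lG^{m_l}_{t_l}(y_l)\ge\liminf_lG^m_{t_l}(y_l)\ge G^m_{t-}(y).$$
By \eqref{leftlimit}, the left-hand side is at least $G_{t-}(y)$. This contradicts $\eta'>\eta$.
\end{proof}

\end{document}
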